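# Almost linear universal geometric graphs for planar graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a geometric graph with $n^{1+o(1)}$ vertices and edges that contains a crossing-free straight-line drawing of every $n$-vertex planar graph. This answers a question of Frati, Hoffmann and Tóth up to a subpolynomial factor. The best previous bound was $n^{2+o(1)}$ edges. The same method shows that every proper minor-closed class has induced-universal graphs with $n(\log n)^{O(1)}$ vertices and edges.

## 1. Introduction

A *geometric graph* has points of the plane as vertices and straight segments as edges. It is *universal* for a class if it contains a crossing-free copy of every member. Frati, Hoffmann and Tóth [11] constructed a universal geometric graph with $O(n\log n)$ edges for $n$-vertex forests. They asked how many edges are needed for all planar graphs, for which the bounds were $\Omega(n\log n)$ and $O(n^4)$. They also asked about bounded-degree planar graphs, and about trees with a prescribed rotation system.

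Gordon [13], using a reduction of Bannister, Cheng, Devanny and Eppstein [4], recently constructed universal point sets of size $n2^{O(\sqrt{\log n})}$. The complete graph on such a set has $n^{2+o(1)}$ edges, which is the best previous bound I know. We show that the exponent is $1$ in all three questions. Logarithms are binary, $n$ is large, and
$$\eta(n)=(\log n)^{2/3}(\log\log n)^{1/3}.$$

**Theorem 1.** *There is a geometric graph with $n2^{O(\eta(n))}$ vertices and edges, with vertices in general position, that contains a crossing-free copy of every $n$-vertex planar graph. The plane embedding of the copy, including its outer face, may be prescribed.*

Our method also improves the bounds for abstract universal graphs. The previous results are as follows.

- For planar graphs, Babai, Chung, Erdős, Graham and Spencer [3] obtained $O(n^{3/2})$ edges. Esperet, Joret and Morin [9] reduced this to $n2^{O(\sqrt{\log n\log\log n})}$.
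- Dujmović et al. [6] obtained induced-universal graphs with $n^{1+o(1)}$ vertices for planar graphs. Gawrychowski and Janczewski [12] improved this to $n2^{O(\sqrt{\log n})}$.
- Dujmović, Gavoille, Joret, Micek, Morin and Wood [7] attained the last bound for vertices and edges simultaneously. For every proper minor-closed class, they obtained induced-universal graphs with $n2^{O((\log n)^{3/4})}$ vertices and $n^{1+o(1)}$ edges.

**Theorem 2.** *For every proper minor-closed class $\mathcal G$, there is a graph with $n(\log n)^{O(1)}$ vertices and edges that contains every $n$-vertex member of $\mathcal G$ as an induced subgraph. In particular, $\mathcal G$ has adjacency labels of $\log n+O(\log\log n)$ bits.*

Star forests already force $\Omega(n\log n)$ edges (see [9]), so in general only the power of the logarithm can be improved. A recent preprint of Rotbart [16] also treats adjacency labels for planar graphs. I have not been able to compare its final bound with Theorem 2, so I claim no priority for the planar case of that theorem.

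**Method and credit.** Both proofs rest on Lemma 3, which passes from one numbering of an ordered set to another, one binary digit at a time, much as in monotone routing on a butterfly network. It replaces the search-tree sequences of [6, 12].

For Theorem 1, we extend this lemma to piecewise increasing bijections. The extension uses markers in the spirit of Krieger [15], chosen by the ruling-set procedure of [2]. We apply it at each level of a hierarchy built by greedy merging, as in [14]. The final drawing is that of [4].

For Theorem 2, we use interval representations as in [6, 9] and weighted cliques as in [7]. We use concentrators, as in [1, 9], to combine the parts of a tree-decomposition with almost no loss.

## 2. Numbering rows

For a finite nonempty set $J$ of positive integers, let $\operatorname{top}J$ be the integer in $[\min J,\max J]$ divisible by the highest power of two, say $2^e$. It is unique, since a multiple of $2^{e+1}$ lies between any two odd multiples of $2^e$. Call $e$ the *height* of $J$. We use two facts.

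**(T1)** If $\max J<\min J'$, then $\operatorname{top}J<\operatorname{top}J'$.

**(T2)** Every $z\in J$ satisfies $|z-\operatorname{top}J|<2^e$. Hence $z$ and $e$ determine $\operatorname{top}J$, and $|J|<2^{e+1}$.

The second holds because $\operatorname{top}J\pm2^e$ are multiples of $2^{e+1}$.

An integer-valued function $\phi$ on a linearly ordered set *separates* a subset $C$ if it is nondecreasing and $\phi(x)<\phi(c)$ whenever $x<c\in C$. Write $[z]_j=2^j\lfloor z/2^j\rfloor$, which is nondecreasing in $z$. Let $\Sigma_\ell$ be the set of sums of three elements of $\{0,\pm1,\pm2,\pm4,\dots,\pm2^\ell\}$. Then $|\Sigma_\ell|=O(\ell^3)$.

**Lemma 3.** *Order $\mathbb Z\times\mathbb R$ lexicographically. Let $\ell\ge1$, and let $C$ be a subset with $|C|<2^\ell$. There is a function $\phi:\mathbb Z\times\mathbb R\to\{0,\dots,6\ell|C|\}$ that separates $C$ and satisfies*
$$\phi(i+1,x)-\phi(i,x)\in\Sigma_\ell\qquad\text{for all }i,x.$$

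*Proof.* For $b\in\mathbb Z$, put
$$C_b=\{(i,c)\in C:\lfloor i/\ell\rfloor=b\},\qquad r_b(x)=|\{(i,c)\in C_b:c\le x\}|.$$
For $i=b\ell+j$ with $0\le j\le\ell$, define
$$\psi_i(x)=[r_{b-1}(x)]_j+r_b(x)+[r_{b+1}(x)]_{\ell-j}.$$
The two definitions of $\psi_{(b+1)\ell}$ agree, as both equal $r_b+r_{b+1}$. Each $\psi_i$ is nondecreasing, and its middle term makes it separate $\{c:(i,c)\in C\}$. For $j<\ell$ and every $x$,
$$\psi_{i+1}(x)-\psi_i(x)\in\{0,-2^j\}+\{0,2^{\ell-j-1}\}.$$

With $b=\lfloor i/\ell\rfloor$, let $w_i=|C_{b-1}|+|C_b|+|C_{b+1}|$. Let $W_i$ be the least power of two that is at least $w_i$, or $0$ if $w_i=0$. Then $0\le\psi_i\le W_i\le2^\ell$ and $\sum_iW_i\le6\ell|C|$. The function
$$\phi(i,x)=\sum_{i'<i}W_{i'}+\psi_i(x)$$
has the required properties. ∎

**Lemma 4.** *Let $h$ be an increasing homeomorphism of $\mathbb R$, and let $C\subset\mathbb R$ with $|C|<2^\ell$. There is a function $\rho:\mathbb R\to\{0,\dots,6\ell|C|\}$ that separates $C$ and satisfies $\rho(h(x))-\rho(x)\in\Sigma_\ell$ for all $x$.*

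*Proof.* Let $U$ be a component of the open set $\{x:h(x)\ne x\}$ that meets $C$. Choose $g\in\{h,h^{-1}\}$ with $g(x)>x$ on $U$, and choose $u\in U$. The map $(i,x)\mapsto g^i(x)$ is an order isomorphism from $\mathbb Z\times[u,g(u))$ onto $U$.

Lemma 3 therefore gives a function on $U$ that separates $C\cap U$ and changes by an element of $\Sigma_\ell$ under $h$. Extend it by $0$ to the left of $U$ and by $6\ell|C\cap U|$ to the right.

Let $\rho$ be the sum of these functions and of the indicators of $[c,\infty)$ for those $c\in C$ fixed by $h$. At most one summand differs between $x$ and $h(x)$. ∎

## 3. Interval exchanges

In this section, intervals have the form $[p,q)$. Let $X$ be a union of finitely many disjoint bounded intervals, called *blocks*. A bijection $f:X\to X$ is a *$D$-exchange* if:

- each block is partitioned into at most $D$ intervals, called *pieces*;
- $f$ maps each piece by an increasing homeomorphism onto an interval inside a block;
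- each block contains the images of at most $D$ pieces.

**Lemma 5.** *Fix $D\ge2$. For large $K$, there are $s=2^{O(\sqrt{\log K\log\log K})}$, an integer $M\le Ks$, and a set $S$ of at most $s$ integers with the following property.*

*Let $f$ be a $D$-exchange, and let $C\subset X$ have at most $K$ points in each block. Then there is $\lambda:X\to\{0,\dots,M-1\}$ that separates $C$ on each block and satisfies $\lambda(fx)-\lambda(x)\in S$ for all $x$.*

*Proof.* Put $R=2\lceil\sqrt{\log K/\log\log K}\,\rceil$. We choose markers along the orbits of $f$, assign numbers to the markers, and interpolate between consecutive markers.

We repeatedly use the following observation. Prescribe the pieces containing $f^tx$ for $t_0\le t\le t_1$, where $t_0\le0\le t_1$. The solutions $x$ form an interval, possibly empty. On it, each $f^t$ with $t_0\le t\le t_1+1$ is increasing and continuous, with image in one block. For $t_0=0$ this follows by induction on $t_1$. The general case follows by applying $f^{-t_0}$.

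*Step 1: colouring.* The *word* of $x$ is the sequence of pieces containing $x,fx,\dots,f^{2R-1}x$. The points with word $w$ form an interval $Z_w$. Join two distinct words $w,w'$ if $f^t(Z_w)$ meets $Z_{w'}$ for some $1\le t\le R$.

Two families, each of $q$ disjoint intervals, have at most $2q$ intersecting pairs, because in each such pair one interval contains the left endpoint of the other. Hence any $q$ words span at most $2qR$ edges. The graph is thus $4R$-degenerate. Colour it properly by binary strings of length $b=\lceil\log(4R+1)\rceil$, and give each point the colour of its word.

*Step 2: markers.* Start with $F_0=X$. For $j=1,\dots,b$, obtain $F_j$ from $F_{j-1}$ by deleting each $x$ whose $j$th colour bit is $1$ and for which some $f^tx\in F_{j-1}$, with $|t|\le R$, has $j$th bit $0$. Call the points of $F_b$ *markers*. They have three properties.

(a) For every $x$, some $f^tx$ with $|t|\le bR$ is a marker. Indeed, a point that causes a deletion survives that round.

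(b) If $x$ and $f^tx$ are markers and $1\le t\le R$, then they have the same word. Indeed, their colours agree in every bit.

(c) Whether $x$ is a marker depends only on the words of $f^tx$ for $|t|\le bR$.

For $x\in X$, let $p\ge0$ and $q\ge1$ be least such that $f^{-p}x$ and $f^qx$ are markers. By (a), $p,q\le2bR+1$.

Put $L=(3b+3)R$. An *atom* is a nonempty set obtained by prescribing the pieces containing $f^tx$ for $|t|\le L$. Atoms are intervals, and each block consists of at most $A=D^{2L+1}$ atoms. By (c), the integers $p,q$ and the words of $f^{-p}x$ and $f^qx$ are constant on each atom.

*Step 3: numbering the markers.* Let $C^*=\bigcup_{|t|\le L}f^t(C)$. An atom contains at most $(2L+1)K$ points of $C^*$. Let $\ell$ be least with $2^\ell>(2L+1)AK$, and put $M_0=12\ell2^\ell$.

For each word $w$, define an increasing homeomorphism $h_w$ of $\mathbb R$ as follows. If $w$ has least period $\tau\le R$, let $h_w$ extend $f^\tau$ from the interval of points whose words begin with the first $\tau$ letters of $w$. Otherwise let $h_w$ be the identity.

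Apply Lemma 4 to $h_w$ and the points of $C^*$ in the block containing $Z_w$. This gives a function $\rho_w<M_0/2$. For a marker $y$ with word $w$, put $\rho(y)=\rho_w(y)$.

Suppose that $y$ and $f^ty$ are markers, with $1\le t\le R$. By (b) they have the same word $w$, so $t$ is a period of $w$. The Fine–Wilf theorem [10] says that a word of length at least $t+\tau$ with periods $t$ and $\tau$ has period $\gcd(t,\tau)$. Hence the least period $\tau$ divides $t$, and $f^ty=h_w^{t/\tau}(y)$. Therefore
$$\rho(f^ty)-\rho(y)\text{ is a sum of at most }R\text{ elements of }\Sigma_\ell.\tag{1}$$

*Step 4: interpolation.* Let $g=\lceil2(\log M_0)/R\rceil$, so that $[\rho(y)]_{gR/2}=0$ for every marker $y$. Given $x$, put $u=\rho(f^{-p}x)$ and $v=\rho(f^qx)$, and define
$$\mu(x)=\begin{cases}u&\text{if }p+q\le R,\\ [u]_{g\max(0,\,p-R/2)}+[v]_{g\max(0,\,R/2-p)}&\text{if }p+q>R.\end{cases}$$
Then $0\le\mu<M_0$, and $\mu=\rho$ on markers. On any atom, both $u$ and $v$, as functions of $x$, separate $C$. At least one of them appears untruncated, so $\mu$ also separates $C$ on the atom.

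There are three cases for $\mu(fx)-\mu(x)$.

- If $q\ge2$, then passing to $fx$ increases $p$ by one and preserves $u$, $v$ and $p+q$. The difference is $\pm a2^{gj}$ with $0\le a<2^g$ and $0\le j<R/2$.
- If $q=1$ and $p+q>R$, then $p\ge R$, so $\mu(x)=v=\mu(fx)$.
- If $q=1$ and $p+q\le R$, then the difference is $v-u$, and (1) applies.

Number the atoms of each block $0,1,\dots$ from left to right. Let $\iota(x)$ be the number of the atom containing $x$, and put $\lambda(x)=M_0\iota(x)+\mu(x)$. This function separates $C$ on each block and is less than $M=AM_0$. Its differences under $f$ lie in a set $S$ depending only on $K$ and $D$, with
$$|S|\le2A\bigl(|\Sigma_\ell|^R+R2^g\bigr).$$

Finally, $L=O(R\log R)$ and $\ell=\log K+O(L)$. Both $\log(M/K)$ and $\log|S|$ are therefore
$$O\bigl(R\log\log K+(\log K)/R\bigr)=O\bigl(\sqrt{\log K\log\log K}\bigr).\qquad∎$$

## 4. Two noncrossing matchings

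Consider two matchings on the positions $1,\dots,m$, whose edges are called *upper arcs* and *lower arcs*. Assume that each is *noncrossing*: it has no two arcs $xy,x'y'$ with $x<x'<y<y'$. A quadruple $x_1<x_2<x_3<x_4$ is:

- a *chain* if $x_1x_2$ and $x_3x_4$ are upper arcs and $x_2x_3$ is a lower arc;
- a *nest* if $x_2x_3$ is an upper arc and $x_1x_4$ is the shortest upper arc strictly covering it.

Chains and nests will represent the edges of a planar graph.

**Proposition 6.** *For large $m$, there are $N=m^{O(1)}$ and a set $\mathcal Q\subseteq\{1,\dots,N\}^4$ of size $m2^{O(\eta(m))}$ with the following property. For any two noncrossing matchings on $1,\dots,m$, some strictly increasing map $\theta:\{1,\dots,m\}\to\{1,\dots,N\}$ sends every chain and every nest into $\mathcal Q$.*

*Proof.* Put $K=2^{\lceil\eta(m)\rceil}$. Take $s,M,S$ from Lemma 5 with $D=200$, enlarging $s$ if necessary so that $s\ge\log K$.

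*Step 1: a hierarchy.* In a partition of the positions into intervals, the *degree* of a part is the number of other parts joined to it by an arc. The quotient graph is planar: draw the arcs above and below a line, and contract the intervals. Hence the degrees of $p$ parts sum to at most $6p$.

Let $\mathcal P_0$ be the partition into singletons. Starting from $\mathcal P_{i-1}$, repeatedly merge two consecutive parts if their current degrees sum to at most $24$ and their union contains at most $K$ parts of $\mathcal P_{i-1}$. When no merge is possible, call the result $\mathcal P_i$. A merge does not increase the degree of any other part, so all degrees stay at most $24$.

Let $p=|\mathcal P_i|$, and take $\lfloor p/2\rfloor$ disjoint pairs of consecutive parts. At most $p/4$ of these pairs violate the degree condition, and at most $|\mathcal P_{i-1}|/K$ violate the size condition. Hence $p\le4|\mathcal P_{i-1}|/K+2$. By induction, $|\mathcal P_i|\le m(4/K)^i+4$.

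Put $d=\lceil\log m/\log(K/4)\rceil+1$. Then $|\mathcal P_{d-1}|\le5$, and we take $\mathcal P_d$ to have a single part.

In Steps 2–4, fix a level $i\in\{1,\dots,d\}$. Call the parts of $\mathcal P_i$ *blocks* and those of $\mathcal P_{i-1}$ *cells*.

*Step 2: an exchange.* An upper arc is *active* if its ends lie in different blocks. Within a block, all right ends of active upper arcs precede all left ends of active upper arcs, since otherwise two arcs would cross. Split the block into two intervals, called *halves*, with the first containing those right ends and the second those left ends. A half may be empty.

A lower arc is *active* if its ends do not lie in a common half. This definition ensures:
$$\text{if both upper arcs of a chain are active, so is its lower arc.}\tag{2}$$

An upper *band* consists of all upper arcs between two given distinct blocks. A lower band consists of all lower arcs between two given distinct halves. We consider only nonempty bands. The arcs of a band are nested. Its two *hulls* are the smallest intervals containing its left ends and its right ends.

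An arc of the same matching with one end in one of these hulls has its other end in one of them too, since the matching is noncrossing. Such an arc is therefore inactive or in the band. It follows that the upper hulls are pairwise disjoint, and so are the lower hulls. A block contains at most $24$ upper hulls and at most $2(2\cdot24+1)=98$ lower hulls.

Replace each position $x$ by the real interval $[x-\frac12,x+\frac12)$. For each upper band, let $\alpha$ interchange its two hulls by a decreasing piecewise linear homeomorphism that interchanges the two ends of each of its arcs. On each maximal remaining interval of a block, let $\alpha$ be the reflection of that interval. This defines an involution away from finitely many half-integers, with at most $200$ pieces per block. Define $\beta$ in the same way from the lower bands.

On the blocks together with their mirror images in $0$, define
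$$f(x)=-\alpha(x),\qquad f(-x)=\beta(x)\qquad(x>0).$$
Take all blocks and pieces to be closed on the left and open on the right, extending $f$ by continuity at left endpoints. Then $f$ is a $200$-exchange.

Apply Lemma 5, with $C$ the set of left endpoints of the real cells. For each position $x$, put
$$\Lambda(x)=M+\lambda(x)-\lambda(-x)\in\{1,\dots,2M\}.$$
Within a block, $\Lambda$ is nondecreasing, and it increases strictly from one cell to the next.

For an active upper arc $xy$, we have $f(x)=-y$ and $f(y)=-x$. For an active lower arc, we have $f(-x)=y$ and $f(-y)=x$. Thus every active arc $xy$ satisfies
$$\Lambda(x)+\Lambda(y)-2M\in\pm(S+S).\tag{3}$$

*Step 3: digits.* Call a cell *special* if it contains an end of the innermost arc of an upper band. For a cell $c$, let $\sigma(c)\le24$ be the number of special cells strictly to its left in its block. The *digit* of $c$, and of every position in it, is
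$$(\sigma(c),\infty)\ \text{ if }c\text{ is special},\qquad(\sigma(c),\operatorname{top}\Lambda(c))\ \text{ otherwise}.$$
There are $O(M)$ possible digits. By (T1), the digits of the cells of a block increase strictly in lexicographic order.

*Step 4: digits of a quadruple.* Fix a chain or nest. Call the level *critical* for it if two of its positions lie in the same block but in different cells. At most three levels are critical, because the number of parts meeting the quadruple drops at each one.

Suppose the level is not critical. We claim that some subset $Z$ of the quadruple is connected by active arcs, and that each of the four positions lies in a special cell or in a cell meeting $Z$.

For a chain, each inactive arc has both ends in one cell. By (2), the active arcs form a subpath. Take $Z$ to be its vertex set, or $\{x_1\}$ if there are no active arcs.

For a nest, there are three cases.

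- If $x_1x_4$ is inactive, all four positions lie in one cell. Take $Z=\{x_1\}$.
- If $x_1x_4$ is innermost in its band, then $x_1$ and $x_4$ lie in special cells. Take $Z=\{x_2,x_3\}$ if $x_2x_3$ is active, and $Z=\{x_2\}$ otherwise.
- Otherwise, the band of $x_1x_4$ contains an arc $yy'$ with $x_1<y<y'<x_4$. This arc neither crosses nor strictly covers $x_2x_3$. Hence $x_2,x_3\in[x_1,y]\cup[y',x_4]$. Each of them shares a block, and so a cell, with $x_1$ or $x_4$. Take $Z=\{x_1,x_4\}$.

This proves the claim. By (3), there are $O(M|S|^6)$ possibilities for $\Lambda$ on $Z$. By (T2), each of the four digits then has $O(\log M)$ possibilities. So at a noncritical level, the four digits form one of $Ks^{O(1)}$ tuples, from a list that depends only on $K$.

*Step 5: counting.* Assign to each position its string of digits at levels $d,d-1,\dots,1$. Let $\theta$ be the lexicographic rank of this string among all strings of $d$ digits. For $x<y$, consider the least level at which they share a block. Their digits agree above this level, and at this level $x$ has the smaller digit. Hence $\theta$ is strictly increasing.

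Let $\mathcal Q$ consist of the quadruples of strings whose digits belong to the list of Step 4 at all but at most three levels. Since $K^d\le4^dK^2m$,
$$|\mathcal Q|\le(d+1)^3\bigl(Ks^{O(1)}\bigr)^{d+9}\le m\,2^{O(\log K+d\log s)}=m\,2^{O(\eta(m))}.$$
The number $N$ of strings satisfies the same bound. ∎

## 5. Proof of Theorem 1

By adding edges, we may assume that the given plane graph $G$ is a triangulation. Let its outer vertices be $v_1,v_2,v_n$ in counterclockwise order.

We use the canonical ordering of de Fraysseix, Pach and Pollack [5]. It consists of an ordering $v_1,\dots,v_n$ and paths $P_2=v_1v_2,P_3,\dots,P_n$ from $v_1$ to $v_2$. For $k\ge3$, the earlier neighbours of $v_k$ form a subpath $w_0,\dots,w_r$ of $P_{k-1}$, with $r\ge1$. The path $P_k$ is obtained by replacing this subpath with $w_0,v_k,w_r$.

**Encoding by arcs.** We build a sequence containing two symbols $a_v,b_v$ for each vertex $v$, joined by an upper arc. Start with $a_{v_1}a_{v_2}b_{v_2}b_{v_1}$, and call $v_1$ the *parent* of $v_2$.

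To add $v=v_k$, insert $a_vb_v$ immediately after $a_{w_0}$, and call $w_0$ the parent of $v$. Add lower arcs from $b_v$ to each of $a_{w_1},\dots,a_{w_r}$.

The upper arcs are noncrossing. The shortest one strictly covering $a_vb_v$ belongs to the parent of $v$.

The lower arcs may share ends, but they do not cross. To see this, maintain the following invariant: the symbols $a_w$ for $w\in P_k$ occur in path order, and none lies strictly under a lower arc. When $v$ is added, $a_v$ and $b_v$ lie under no old lower arc, because such an arc starts at a $b$-symbol and would strictly cover $a_{w_0}$. Thus neither end of a new lower arc lies strictly under an old one, and no crossing appears. The new lower arcs lie between $a_v$ and $a_{w_r}$, so the invariant persists.

Replace $a_v$ and $b_v$ by runs $A_v$ and $B_v$, each of $\deg(v)$ consecutive positions. Match $A_v$ to $B_v$ by nested upper arcs. Give the lower arcs distinct ends in these runs, placing the longer arc outside whenever two shared an end. We obtain two noncrossing matchings on $m=12n-24$ positions.

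Every edge $vw$ of $G$ gives a chain or nest with one position in each of $A_v,B_v,A_w,B_w$. For a parent edge, take the innermost arc of the parent and the outermost arc of the child. For any other edge, take its lower arc and the two incident upper arcs.

**The host.** Take $\theta$ from Proposition 6, and map each vertex $v$ to the pair
$$(X_v,Y_v)=\bigl(\operatorname{top}\theta(A_v),\ \operatorname{top}\theta(B_v)\bigr).$$
By (T1), the numbers $X_v,Y_v$ are ordered exactly as the symbols $a_v,b_v$.

By (T2), the image of an edge is determined by a member of $\mathcal Q$, its type (chain or nest), and four heights. Let $U$ be the graph formed by all images of edges, over all $G$. It has $O(|\mathcal Q|\log^4N)=n2^{O(\eta(n))}$ edges, and at most twice as many vertices.

Give the vertices $(X,Y)$ of $U$ distinct abscissas in increasing order of $X$. Then choose their ordinates one at a time, in decreasing order of $Y$. Break ties arbitrarily in both orders. Place each new point higher than all previous points and above every line through two previous points. No three points are collinear.

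In the resulting drawing of $G$, a vertex $v$ is to the left of $w$ exactly when $a_v<a_w$. It is higher than $w$ exactly when $b_v<b_w$. The choice of ordinates also gives the following rule.

**(O)** If $v$ is higher than both $w$ and $p$, then $p$ lies on the right of the directed line from $w$ to $v$ exactly when $p$ has a larger abscissa than $w$.

**No crossings.** For each edge $vw$ with $v$ higher than $w$, either $w$ is the parent of $v$, or $b_va_w$ is a lower arc.

Suppose that $vw$ and $v'w'$ cross, where $v$ is the highest of the four vertices and $v'$ is higher than $w'$. Then $w$ is lower than $v'$, so
$$b_v<b_{v'}<b_w.$$
By (O), $a_w$ lies between $a_{v'}$ and $a_{w'}$.

If $w'$ is the parent of $v'$, then $a_{w'}<a_w<a_{v'}<b_{v'}<b_w$. The upper arc of $w$ therefore covers that of $v'$ and is shorter than that of $w'$, a contradiction.

Otherwise, $b_{v'}a_{w'}$ is a lower arc and $a_{v'}<a_w<a_{w'}$. Since $b_{v'}<b_w$ and the upper arcs do not cross, we have $b_{v'}<a_w$. Thus
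$$b_v<b_{v'}<a_w<a_{w'}.$$
In particular, $w$ is not the parent of $v$. So $b_va_w$ is a lower arc crossing $b_{v'}a_{w'}$, again a contradiction.

**The embedding.** The sequence of symbols begins with $a_{v_1}a_{v_n}b_{v_n}$ and ends with $a_{v_2}b_{v_2}b_{v_1}$. By (O) and the choice of ordinates, the triangle $v_1v_2v_n$ is counterclockwise and contains all other vertices. The spherical embedding of a triangulation is unique up to reflection, so the drawing has the prescribed embedding. ∎

## 6. Proof of Theorem 2

Constants in this section depend on $\mathcal G$. Say that an object $y$ is *recoverable* from $x$ if $y=\Phi(x,\tau)$, where $\tau$ is a string of $O(\log\log n)$ bits and the function $\Phi$ depends only on $n$ and $\mathcal G$. Thus $x$ determines a list of $(\log n)^{O(1)}$ candidates for $y$. A bounded number of recoveries can be composed.

We will give each vertex a name and an address of size $O(n)$, so that the names of its out-neighbours and their out-neighbours are recoverable from its address.

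### 6.1 Structure

In a tree-decomposition, an *adhesion set* is the intersection of two adjacent bags. The *torso* of a bag is its induced graph with its adhesion sets made into cliques. In the strong product $H\boxtimes P$, distinct vertices are adjacent if they are equal or adjacent in each coordinate. We use two published results.

- For some $k$ depending on $\mathcal G$, every $G\in\mathcal G$ has a tree-decomposition in which every torso, after deleting at most $k$ *apex* vertices, is a subgraph of $H\boxtimes P$ for some path $P$ and some $H$ of treewidth at most $k$ [8].
- A graph with at most $n$ vertices and bounded treewidth has pathwidth $O(\log n)$ (Scheffler; see [9]).

For a set-valued function $\Gamma$, write $\Gamma(Q)=\bigcup_{v\in Q}\Gamma(v)$.

**Lemma 7.** *Every $G\in\mathcal G$ admits the following data.*

1. *Sets $\Gamma(v)$ of bounded size, each consisting of $v$ and some of its neighbours, such that every edge $uv$ has $u\in\Gamma(v)$ or $v\in\Gamma(u)$.*
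2. *A tree-decomposition in which each bag $B_t$ is identified with a subset of $(V(H_t)\times\mathbb Z)\sqcup A_t$, where $|A_t|$ and the treewidth of $H_t$ are bounded.*

*Call a subset of $B_t$ local if it lies in $(Y\times\{i-2,\dots,i+2\})\cup A_t$ for some clique $Y$ of $H_t$ and some $i$. Every adhesion set is local in both of its bags, and every set $\Gamma(\Gamma(v))$ is local in some bag.*

*Proof.* We first note a general fact. If each $\Gamma(v)$ consists of $v$ and some neighbours, then replacing every bag $B$ by $\Gamma(B)$ gives a tree-decomposition. Moreover, each adhesion set $Q$ is replaced by $\Gamma(Q)$.

Indeed, the new subtree of a vertex $w$ is the union of the old subtrees of the vertices $u$ with $w\in\Gamma(u)$. Each of these meets the old subtree of $w$. Their union is therefore a subtree, and each of its edges belongs to one of them.

Take the decomposition $(B_t^0)$ from [8], and root it. Let $A_t^0$ consist of the apices at $t$ and the adhesion set towards its parent. This set has bounded size, since cliques of torsos do. The rest of the torso is a subgraph of some $H_t^0\boxtimes P$. Orient $H_t^0$ with bounded outdegree, and let $N(h)$ consist of $h$ and its out-neighbours.

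For a vertex $v$, let $t=t(v)$ be the node nearest the root whose bag contains $v$. Put into $\Gamma(v)$ the vertex $v$ and its neighbours in $A_t^0$. If $v=(h,i)\notin A_t^0$, also include its neighbours in $N(h)\times\{i-1,i,i+1\}$.

Every edge $uv$ lies, after possibly swapping its ends, in $B^0_{t(v)}$. Either $u\in A^0_{t(v)}$, or $t(u)=t(v)$. In both cases the edge satisfies item 1.

Set $B_t=\Gamma(B_t^0)$ and $A_t=\Gamma(A_t^0)$. Then $B_t\setminus A_t\subseteq B_t^0\setminus A_t^0$, so these vertices keep their product coordinates. Form $H_t$ by making $N(N(Y))$ a clique for each bag $Y$ of a bounded-width tree-decomposition of $H_t^0$. The general fact, applied twice, shows that $H_t$ has bounded treewidth.

An old adhesion set $Q$ at $t$ is a clique of the torso. It therefore lies in some $(Y\times\{i,i+1\})\cup A_t^0$, and $\Gamma(Q)$ is local. Finally, let $t=t(v)$. The set $\Gamma(\Gamma(v))\subseteq B_t$ lies in $A_t$ if $v\in A_t^0$. Otherwise $v=(h,i)$, and it lies in $(N(N(h))\times\{i-2,\dots,i+2\})\cup A_t$. ∎

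### 6.2 One bag

**Lemma 8.** *Let $Q_1,\dots,Q_r$ be local subsets of one bag, with positive integer weights $w_j$ of total $W\le n^2$. There are distinct local names for the vertices of $\bigcup_jQ_j$, and integer codes $0\le c_j\le\Delta W/w_j$, where $\Delta=O(\log n)$ depends only on $n$, such that:*

1. *indices with equal weights have distinct codes;*
2. *the name of every $v\in Q_j$ is recoverable from $(w_j,c_j)$.*

*Proof.* Delete unused vertices of $H=H_t$, so that it has at most $n$ vertices. A path-decomposition of width $O(\log n)$ gives open real intervals $I_h$, for $h\in V(H)$, such that the intervals of each clique have a common open subinterval. Colour $V(H)$ with $O(\log n)$ colours so that intervals of the same colour are disjoint.

Let $Y_j$ and $i_j$ witness that $Q_j$ is local. Choose sets $T_j\subset\bigcap_{h\in Y_j}I_h$ of sizes $w_j$, with pairwise disjoint convex hulls. Apply Lemma 3, with $\ell=\lceil\log(5n^2+1)\rceil$, to
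$$C=\bigcup_j\{i_j-2,\dots,i_j+2\}\times T_j.$$
Add $1$ to the resulting function $\phi$ to make it positive.

For $v=(h,i)\in\bigcup_jQ_j$, let $J_v=\phi(C\cap(\{i\}\times I_h))$. Its name consists of the colour of $h$ and $\operatorname{top}J_v$. These names are distinct by (T1), since $\phi$ is strictly increasing on $C$. Give the vertices of $A_t$ distinct names from a separate fixed set of bounded size. Those names are trivially recoverable.

Put $y_j=\phi(i_j,\min T_j)\le31\ell W$ and $c_j=\lfloor y_j/w_j\rfloor$. The $y_j$ are distinct, and $y_j<y_{j'}$ implies $y_{j'}\ge y_j+w_j$. This proves item 1, with $\Delta=31\ell$.

Let $v=(h,i)\in Q_j$, and let $e$ be the height of $J_v$. Since $J_v\supseteq\phi(\{i\}\times T_j)$, we have $w_j<2^{e+1}$ by (T2). Also, $y_j+\delta\in J_v$ for some $\delta\in\Sigma_\ell+\Sigma_\ell$. Hence $\operatorname{top}J_v$ is a multiple of $2^e$ within distance $3\cdot2^e$ of $w_jc_j+\delta$. Specifying the colour, $e$, $\delta$ and this multiple takes $O(\log\log n)$ bits. ∎

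### 6.3 Packing with almost no loss

Put $\varepsilon=1/\lceil\log n\rceil$. Call an integer *round* if it equals $\lfloor(1+\varepsilon)^a\rfloor$ for some integer $a\ge0$. Rounding a positive integer up to a round one multiplies it by at most $1+\varepsilon$. Let $\kappa=O(\log^2n)$ be the number of round integers up to $n^2$.

**Lemma 9.** *Suppose the weights in Lemma 8 are round. Every interval $J$ of $\lfloor(1+3\varepsilon)W\rfloor$ integers contains disjoint subintervals $J_j$, of lengths $w_j$, such that $(w_j,c_j)$ is recoverable from every $z\in J_j$.*

*Proof.* Put $E=\lceil4\Delta\kappa/\varepsilon\rceil$. For each $q\le4n^2$, we first fix a bipartite graph between the codes $0,\dots,Eq-1$ and $q$ *slots*. We require that each slot have degree $(\log n)^{O(1)}$, and that any $a$ codes with $(1+\varepsilon)(a-1)\le q$ have at least $a$ neighbours.

Take the union of $d$ independent uniformly random $E$-to-one maps from codes to slots. One map sends $a$ given codes into $a-1$ given slots with probability at most $((a-1)/q)^a\le(1+\varepsilon)^{-a}$. The probability of failure is therefore at most
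$$\sum_{a\ge1}\bigl(Eq^2(1+\varepsilon)^{-d}\bigr)^a,$$
which is less than $1$ for a suitable $d=O(\log^2n)$. Slot degrees are at most $dE$, so the required graph exists.

Let $u$ be the largest power of two not exceeding $\max(1,\varepsilon W/\kappa)$. For each weight $w$ occurring $m_w\ge1$ times, reserve a *region* whose length is $w\lfloor(1+\varepsilon)m_w\rfloor$ rounded up to a multiple of $u$. Place the regions consecutively, starting at the first multiple of $u$ in $J$. They fit, because the space needed is an integer at most
$$(1+\varepsilon)W+(\kappa+1)(u-1)\le(1+3\varepsilon)W.$$

Divide the region for $w$, from the left, into as many slots of length $w$ as fit. Their number $q$ satisfies
$$q\ge\lfloor(1+\varepsilon)m_w\rfloor\ge(1+\varepsilon)(m_w-1),\qquad q\ge\frac{u}{2w}>\frac{\varepsilon W}{4\kappa w}.$$
By the second inequality, all codes of weight $w$ are less than $Eq$. By the first inequality and Hall's theorem, they can be matched to distinct slots in the fixed bipartite graph. Let $J_j$ be the slot matched to $c_j$.

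Given $z\in J_j$, specify $w_j$, $\log u$, and the two boundaries of the region. These boundaries are multiples of $u$ within distance $O(\kappa u/\varepsilon)$ of $z$, so this takes $O(\log\log n)$ bits. We now know $q$ and the slot, and $c_j$ is one of its at most $dE$ neighbours. ∎

### 6.4 Addresses and names

Take the data of Lemma 7. For each vertex $v$, place the *request* $\Gamma(\Gamma(v))$ at a node where it is local. We process the decomposition tree recursively.

Given a subtree $T$ containing at least one request, choose a *centre* $t$ such that each component of $T-t$ contains at most half of its requests. Recurse on the components that contain requests. Define the *items* of $T$ as follows.

- Each request at $t$ is an item of weight $1$. Its local set is the request itself.
- Each processed component $T'$ of $T-t$ is an item. Its weight is $\operatorname{len}(T')$ rounded up to a round integer. Its local set is the adhesion set between $t$ and $T'$.

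If the items have total weight $W$, put $\operatorname{len}(T)=\lfloor(1+3\varepsilon)W\rfloor$. By induction, a subtree with $r\le n$ requests satisfies
$$\operatorname{len}(T)\le r\bigl((1+\varepsilon)(1+3\varepsilon)\bigr)^{\lfloor\log r\rfloor+1}=O(r).$$
In particular, all total weights are at most $n^2$.

Now assign intervals $J(T)$ of length $\operatorname{len}(T)$ from the top down. The interval of the whole tree starts at $1$. At each processed subtree $T$, apply Lemmas 8 and 9 to its items and to $J(T)$. A component $T'$ takes as $J(T')$ the first $\operatorname{len}(T')$ integers of its item's interval. The request of $v$ receives a single integer $z(v)=O(n)$, the *address* of $v$.

Define the *home* of a vertex $u$ by descending from the whole tree. As long as the centre's bag does not contain $u$, all bags containing $u$ lie in one component. That component contains the request of $u$, so it is processed, and we move to it. The home is the first subtree whose centre's bag contains $u$.

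Suppose that $u$ has home $T$ and that $u\in\Gamma(\Gamma(v))$. The request of $v$ lies at a bag containing $u$, and hence in $T$. It is either an item of $T$, or it lies in a component whose adhesion set contains $u$. In both cases,
$$z(v)\text{ lies in the interval of an item of }T\text{ whose local set contains }u.\tag{4}$$
Taking $v=u$ shows that $u$ has a local name at $T$. Define its global name by
$$\nu(u)=\bigl(\text{recursion depth of }T,\ \operatorname{top}J(T),\ \text{local name of }u\text{ at }T\bigr).$$

Subtrees at the same depth have disjoint intervals, so global names are distinct. The depth is at most $\log n$. By (4), (T2), and Lemmas 8 and 9,
$$\nu(u)\text{ is recoverable from }z(v)\text{ whenever }u\in\Gamma(\Gamma(v)).\tag{5}$$

### 6.5 The universal graph

Give $u$ the *label* $\bigl(\nu(u),\{\nu(w):w\in\Gamma(u)\}\bigr)$. The sets $\Gamma(u)$ have bounded size. By (5), the label of $u$ is therefore recoverable from $z(v)$ whenever $u\in\Gamma(v)$. Each of the $O(n)$ possible addresses thus has a list of $(\log n)^{O(1)}$ candidate labels, independent of $G$.

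Let the vertices of the host be all labels on these lists. Join two distinct labels if they occur on a common list and the first entry of one belongs to the second entry of the other. The host has $n(\log n)^{O(1)}$ vertices and edges.

Distinct vertices of $G$ receive distinct labels. If $uv$ is an edge, say with $u\in\Gamma(v)$, then both labels are on the list of $z(v)$, and they are adjacent. Conversely, if the labels of distinct vertices $u,v$ are adjacent, then $u\in\Gamma(v)$ or $v\in\Gamma(u)$, so $uv$ is an edge. Hence the copy of $G$ is induced.

Writing the index of each host vertex in binary gives adjacency labels of $\log n+O(\log\log n)$ bits. ∎

It remains open whether the factor $2^{O(\eta(n))}$ in Theorem 1 can also be made polylogarithmic. That would require improving the best known bound for universal point sets.
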